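\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repeatmain}{Theorem \ref{thm:main}}
\newtheorem*{repeatcriterion}{Theorem \ref{thm:criterion}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\Yb}{\overline Y}
\newcommand{\Zb}{\overline Z}
\newcommand{\Zt}{\widetilde Z}
\newcommand{\rd}{\mathrm{rd}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fix}{Fix}
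\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Kodaira dimension in $\ell$-adic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex variety with an $\ell$-adic local system whose monodromy group has semisimple Lie algebra. The open subgroups of this group define finite covers of $X$ that generalise modular curves. We show that all but finitely many of them dominate a positive-dimensional variety of general type. For curves this is a theorem of Cadoret and Tamagawa, and in higher dimension it settles the semisimple case of a conjecture of Cadoret. The proof describes the boundary of a cover by monodromy data, in a way that resembles Glynn's for Hurwitz spaces. We deduce a geometric form of Fried's modular tower conjecture for any number of branch points. We also show that the Bombieri--Lang conjecture implies the arithmetic form of Fried's conjecture, and the uniform boundedness of $\ell$-primary torsion on abelian varieties of any dimension.
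\end{abstract}

\maketitle

\section{Introduction}

A \textit{level cover} of a smooth complex variety $X$ is a finite \'etale cover defined by the monodromy of a local system. If $\rho:\pi_1(X)\to\Pi$ is a homomorphism with dense image in a compact $\ell$-adic Lie group, then each open subgroup $U\le\Pi$ gives a connected level cover $X_U$ with fibre $\Pi/U$. The basic examples are the modular curves $Y_0(\ell^n)$ and $Y_1(\ell^n)$. Their genera tend to infinity, and by Faltings' theorem this limits their rational points.

Cadoret and Tamagawa prove that the genus grows in the same way over any curve $X$, provided that the Lie algebra of $\Pi$ is perfect \cite{CT12a,CT12b}. In higher dimension, the role of large genus is played by general type. Here much is known for \textit{full} level structures \cite{Mum77,Nad89,AV18,Bru20}, which ramify highly along every boundary divisor with infinite monodromy.

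The covers that govern torsion points and Galois images are of a different kind. Like $Y_1(\ell^n)$, they can keep unramified boundary components at every level. Cadoret conjectures that high level covers are nevertheless governed by varieties of general type, and explains the consequences that this would have for rational points \cite{Cad25}.

In this paper, we prove such a statement in every dimension when the monodromy is semisimple. We say that $\rho$ is \textit{big} if it has infinite monodromy on every positive-dimensional subvariety through a very general point (Section \ref{subsec:big}). The theorem is proved in Section \ref{sec:towers}.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth variety, let $\Pi$ be a compact $\ell$-adic Lie group with semisimple Lie algebra $\g$, and let $\rho:\pi_1(X)\to\Pi$ have dense image. For all but finitely many open subgroups $U\le\Pi$, the cover $X_U$ has a dominant rational map to a positive-dimensional variety of general type. If $\g$ is simple and $\rho$ is big, then all but finitely many of the $X_U$ are themselves of general type.
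\end{theorem}

The main step is a criterion that applies to arbitrary finite covers. For a loop $\gamma$ and a cover $Z$, we write $\Fix_Z(\gamma)$ for the number of sheets of $Z$ that $\gamma$ fixes.

\begin{theorem}\label{thm:criterion}
Let $Y$ be a smooth variety of positive dimension, and let $\tau:\pi_1(Y)\to\GL_m(\C)$ be a big representation whose Zariski closure has semisimple identity component. There exist $c>0$ and a finite set $S\subset\pi_1(Y)\smallsetminus\ker\tau$ with the following property. If $Z\to Y$ is a connected \'etale cover of finite degree $d$, and $\Fix_Z(\gamma)\le cd$ for all $\gamma\in S$, then $Z$ is of general type.
\end{theorem}

\begin{remark}
In Theorem \ref{thm:main}, `semisimple' cannot be weakened to `perfect' once $\dim X\geq2$. The universal elliptic curve over $Y_1(5)$ is a rational surface, and multiplication by $\ell^n$ exhibits it as a level cover of itself, with $\g=\Q_\ell^2\rtimes\mathfrak{sl}_2$.
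\end{remark}

\begin{example}\label{ex:dihedral}
Fix $g\ge2$ and let $N$ be odd. Consider Galois covers of $\mathbb P^1$ with group the dihedral group of order $2N$, branched at $2g+2$ points with involutions as monodromy. Up to M\"obius transformations, such a cover is a hyperelliptic curve $C$ of genus $g$ together with a surjection $\psi:H_1(C,\Z)\to\Z/N$, taken up to sign. We claim that this Hurwitz space is of general type for all large odd $N$.

Let $Y$ be the moduli space of hyperelliptic curves with no extra automorphisms, and let $\tau$ be the monodromy in $\Sp_{2g}(\Z)/\pm1$, made linear by the adjoint representation. Its image contains the image of the level-two subgroup \cite{AC79}, so it is Zariski dense and permutes the pairs $\pm\psi$ transitively. It is big by the Torelli theorem, since Jacobians are constant along a subvariety with finite monodromy.

There are at least $N^{2g}/2$ surjections $\psi$. For a fixed integer matrix $\gamma\neq\pm1$, each of the equations $\psi\circ\gamma=\pm\psi$ imposes a nonzero linear congruence, and so has $O(N^{2g-1})$ solutions. The claim now follows from Theorem \ref{thm:criterion}.
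\end{example}

\subsection{Proof strategy}
Glynn identifies the boundary strata of a compactified Hurwitz space with orbits of multicurves under a liftable mapping class group. He records each orbit by a tree decorated with monodromy, and assembles these trees into a cone complex with integral structure \cite{Gly25}. A similar description holds for an arbitrary finite cover $Z\to Y$. A boundary divisor of $Z$ is described by a lattice point $w$ in the cone complex of $Y$, decorated with a sheet that is fixed by the corresponding loop $\gamma_w$. We do not need to list these divisors. It is enough to bound their total degree, and this is a count of fixed points.

A theorem of Cadorel, Deng and Yamanoi provides a logarithmic pluricanonical form on $Y$ with some positivity to spare. We arrange that its pullback to $Z$ has poles only above a finite set of lattice points, which is independent of $Z$ and whose loops all have nontrivial monodromy. The spare positivity gives a space of sections of size proportional to $\deg(Z/Y)$. Cancelling the poles imposes a number of conditions proportional to $\sum_w\Fix_Z(\gamma_w)$. This proves Theorem \ref{thm:criterion}.

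In an $\ell$-adic tower, we pass to a suitable quotient of $\Pi$ and to the corresponding Shafarevich quotient of $X$. The proportion of sheets fixed by a nontrivial element then tends to zero, and Theorem \ref{thm:main} follows.

\subsection{Relation to rational points}
The \textit{Bombieri--Lang conjecture} states that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. It is open, and the two results of this subsection are conditional on it.

Let $X$ be a smooth geometrically connected variety over a number field $F$, and let $\rho:\pi_1^{\text{\'et}}(X)\to\GL_m(\Z_\ell)$ be continuous. Write $\Pi$ for its image and $\overline\Pi$ for the image of the geometric fundamental group. A point $x\in X(F)$ gives a subgroup $\Pi_x\le\Pi$, the image of $\Gal(\overline F/F)$, which is defined up to conjugacy.

\begin{corollary}\label{cor:open}
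Assume the Bombieri--Lang conjecture, and suppose that $\overline\Pi$ has semisimple Lie algebra. There is an open normal subgroup $\Pi'\le\Pi$ such that the points $x\in X(F)$ with $\Pi_x\not\supset\Pi'$ are not Zariski dense.
\end{corollary}

\begin{corollary}\label{cor:torsion}
Assume the Bombieri--Lang conjecture. For every prime $\ell$ and all $g,d\ge1$, there is a constant $B$ such that $|A(F)[\ell^\infty]|\le B$ for every abelian variety $A$ of dimension $g$ over every number field $F$ of degree at most $d$.
\end{corollary}

\subsection{Application to modular towers}\label{subsec:introMT}
Let $G$ be a finite group of order divisible by $\ell$. Its universal $\ell$-Frattini cover $\widetilde G\to G$ has as kernel a nontrivial, finitely generated, free pro-$\ell$ group $P$. Let $G_n$ be the quotient of $\widetilde G$ by the $n$th iterated Frattini subgroup of $P$, so that $G_0=G$.

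Fix $r\geq3$ nontrivial conjugacy classes of $G$ whose elements have order prime to $\ell$. Each lifts uniquely to a class of $G_n$ with the same order. Let $\cH_n$ be the Hurwitz space of $G_n$-covers of $\mathbb P^1$ with these inertia classes, and let $\cH_n^\rd=\cH_n/\PGL_2$. These spaces form a \textit{modular tower} \cite{Fri95}.

Fried conjectures that high levels of a modular tower have no points over a given number field, and that the geometric reason is that their components are of general type \cite{BF02,Fri06}. The case $r=4$, where the levels are curves, is settled by the work of Cadoret and Tamagawa \cite{CT12a}. The following holds for every $r$, and part (i) is unconditional.

\begin{corollary}\label{cor:MT}
Let $(\cH_n)$ be a modular tower.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $G$ has trivial centre. Let $Z_n\subset\cH_n$ be geometrically irreducible components, all defined over one number field, such that $Z_{n+1}$ maps to $Z_n$. Then, for all large $n$, the component $Z_n^\rd$ dominates a positive-dimensional variety of general type.
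\item Assume the Bombieri--Lang conjecture. For every number field $F$, the set $\cH_n^\rd(F)$ is empty for all large $n$.
\end{enumerate}
\end{corollary}

For dihedral towers, Example \ref{ex:dihedral} shows that the high levels are themselves of general type. This stronger statement is false for some other towers (Remark \ref{rem:product}), and we do not classify the towers for which it holds.

\subsection{Related work}
Abramovich and V\'arilly-Alvarado show that the Bombieri--Lang conjecture rules out full level-$\ell^n$ structures on principally polarised abelian varieties for large $n$ \cite{AV18}. Brunebarbe treats full level covers for general variations of Hodge structure \cite{Bru20}. Corollary \ref{cor:torsion} replaces a full level structure by a single torsion point.

For other levels, the earlier higher-dimensional results that we know concern special bases or special monodromy. Borisov proves that only finitely many subgroups of finite index in $\Sp_4(\Z)$ give threefolds not of general type \cite{Bor99}. Bakker and Tsimerman treat torsion covers of Hilbert modular varieties \cite{BT18}. Cadoret deduces $\ell$-primary torsion bounds from the Bombieri--Lang conjecture for abelian surfaces with real multiplication \cite{Cad12}.

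Several steps of our argument have known models. Comparing a supply of forms with the conditions imposed by the boundary is standard for modular varieties \cite{Tai82,Bor99}. Compactifications with infinite monodromy at infinity appear in \cite{Bru23}. The use of fixed points on $\ell$-adic coset spaces, and the Frattini arguments of Sections \ref{sec:towers} and \ref{sec:points}, follow \cite{CT12b}. The passage from geometry to rational points is the one proposed in \cite{Cad25}, and the link between torsion bounds and modular towers is well known \cite{Fri06,CT12a}. The new ingredients are Theorem \ref{thm:criterion} and its application to arbitrary level covers.

\subsection{Organisation}
\begin{description}[leftmargin=1.5em]
\item[\S\ref{sec:background}] recalls cone complexes, big representations and $\ell$-adic Lie groups.
\item[\S\ref{sec:strata}] describes the boundary of a finite cover by monodromy.
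\item[\S\ref{sec:count}] counts pluricanonical forms on a cover.
\item[\S\ref{sec:forms}] constructs a form on the base, and proves Theorem \ref{thm:criterion}.
\item[\S\ref{sec:towers}] proves Theorem \ref{thm:main}.
\item[\S\ref{sec:points}] proves Corollaries \ref{cor:open} and \ref{cor:torsion}.
\item[\S\ref{sec:MT}] proves Corollary \ref{cor:MT}.
\end{description}

\subsection{Conventions}
Varieties are irreducible and quasi-projective, and are over $\C$ unless another field is named. A variety is of general type if its smooth projective models are. We write line bundles additively. A valuation is evaluated on a Cartier divisor, or on a section of a line bundle, by trivialising near its centre.

\section{Background}\label{sec:background}

\subsection{Cone complexes}
An \textit{snc pair} $(\Yb,D)$ is a smooth projective variety with a simple normal crossings divisor. We write $Y=\Yb\smallsetminus D$. The variety $Y$ is of \textit{log general type} if $K_{\Yb}+D$ is big. This does not depend on the compactification.

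A stratum of $D$ that lies on exactly $k$ components $\{z_1=0\},\dots,\{z_k=0\}$ gives a cone $\R_{\ge0}^k$ with lattice $\Z^k$. These cones glue to a finite cone complex $\Sigma$. By a \textit{lattice point} of $\Sigma$ we always mean a nonzero one. A lattice point $w=(w_1,\dots,w_k)$ determines:
\begin{itemize}
\item the monomial valuation $\ord_w$ of $\C(Y)$, with $\ord_w(z_i)=w_i$;
\item the loop $\gamma_w=\gamma_1^{w_1}\cdots\gamma_k^{w_k}\in\pi_1(Y)$, up to conjugacy, where the $\gamma_i$ are the commuting meridians of the $k$ components.
\end{itemize}
Note that $\ord_w(D)=\sum w_i$. In particular, only finitely many lattice points have $\ord_w(D)$ below a given bound.

We use the following facts from toroidal geometry \cite[Chapter II]{KKMS}. Given finitely many rational polyhedral cones, each inside a cone of $\Sigma$, there is a smooth projective subdivision of $\Sigma$ in which each of them is a union of cones. It defines an snc pair $(Y^*,D^*)$ and a morphism $\mu:Y^*\to\Yb$ that is an isomorphism over $Y$, with
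\[K_{Y^*}+D^*=\mu^*(K_{\Yb}+D).\]
Subdivision does not change the lattice points, their valuations or their loops. The components of $D^*$ correspond to the primitive lattice points on the rays. The same construction resolves the singularities of a projective toroidal embedding without self-intersections, and we call the result a \textit{toroidal resolution}.

\subsection{Big representations}\label{subsec:big}
Let $X$ be a smooth variety and let $\rho$ be a homomorphism from $\pi_1(X)$ to any group. The \textit{monodromy} of $\rho$ on a closed subvariety $V$ is the image of the fundamental group of the normalisation of $V$. We call $\rho$ \textit{big} if there are countably many proper closed subvarieties of $X$ such that every positive-dimensional $V$ not contained in their union has infinite monodromy.

The fundamental group of a normal variety is a quotient of that of any dense open subset. A dominant morphism of normal varieties induces a map of fundamental groups whose image has finite index. It follows that bigness is preserved by passing to a finite \'etale cover, to a dense open subset, or to a smooth partial compactification over which $\rho$ extends.

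\begin{theorem}[Koll\'ar {\cite[Chapter 3]{Kol95}}]\label{thm:kollar}
There is a dominant rational map $f:X\dashrightarrow Y$ with irreducible general fibre, and there are countably many proper closed subvarieties of $X$, with the following property. A closed subvariety $V$ not contained in their union is contracted to a point by $f$ if and only if $\rho$ has finite monodromy on $V$.
\end{theorem}

The map $f$ is called the \textit{Shafarevich map} of $\rho$. The next theorem is our source of positivity. For projective varieties it goes back to Zuo \cite{Zuo96}.

\begin{theorem}[Cadorel--Deng--Yamanoi \cite{CDY}]\label{thm:CDY}
Let $X$ be a smooth quasi-projective variety and let $\mathbf G$ be a connected semisimple algebraic group over $\C$. If there is a big and Zariski dense representation $\pi_1(X)\to\mathbf G(\C)$, then $X$ is of log general type.
\end{theorem}

\subsection{\texorpdfstring{$\ell$}{l}-adic Lie groups}\label{subsec:lie}
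Let $\Pi$ be a compact $\ell$-adic Lie group. We use the following standard facts \cite{DDMS}. A closed subgroup is an analytic submanifold, and it is open exactly when its Lie algebra is that of $\Pi$. The group $\Pi$ has only finitely many open subgroups of each index. It has a finitely generated open normal pro-$\ell$ subgroup $\Pi(1)$.

Let $\Pi(n+1)$ be the Frattini subgroup of $\Pi(n)$. The groups $\Pi(n)$ are open and normal in $\Pi$, and form a neighbourhood basis of the identity. For a closed subgroup $H\le\Pi$,
\begin{equation}\label{eq:frattini}
H\,\Pi(n+1)\supset\Pi(n)\quad\Longrightarrow\quad H\supset\Pi(n).
\end{equation}
Indeed, the hypothesis says that $H\cap\Pi(n)$ generates $\Pi(n)$ modulo its Frattini subgroup.

\begin{lemma}\label{lem:deligne}
For an abelian scheme over a smooth complex variety, the closure of the monodromy on the $\ell$-adic Tate module has semisimple Lie algebra.
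\end{lemma}

\begin{proof}
The Zariski closure $\mathbf G$ of the monodromy has semisimple identity component \cite[4.2.9]{Del71}. The Lie algebra in question is a subalgebra of $\operatorname{Lie}(\mathbf G)\otimes\Q_\ell$ that is normalised by a Zariski dense subgroup. It is therefore an ideal, and so semisimple.
\end{proof}

\section{Boundary strata of finite covers}\label{sec:strata}

Throughout this section, $(\Yb,D)$ is an snc pair of dimension $n$ and $Z\to Y$ is a connected finite \'etale cover with set of sheets $\Omega$. Let $\pi:\Zb\to\Yb$ be the normalisation of $\Yb$ in $Z$.

\subsection{The local model}
We start from the following form of Abhyankar's lemma.

\begin{proposition}\label{prop:local}
Suppose that $y\in\Yb$ lies on exactly $k$ components of $D$, so that their meridians give an action of $\Z^k$ on $\Omega$. The points of $\pi^{-1}(y)$ are in bijection with the orbits of this action. Let $\Lambda\le\Z^k$ be the stabiliser of a sheet. Near the corresponding point, $\pi$ is analytically the product of the identity of $\C^{n-k}$ with the toric morphism to $\C^k$ defined by the cone $\R^k_{\ge0}$ and the inclusion $\Lambda\subset\Z^k$.
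\end{proposition}

\begin{proof}
A small polydisk about $y$ meets $Y$ in a set with fundamental group $\Z^k$. The components of its preimage in $Z$ correspond to the orbits, and each is the cover defined by the stabiliser. The toric morphism is a finite normal extension of this cover over the polydisk, and such an extension is unique.
\end{proof}

\subsection{Divisors and fixed points}
The next corollary converts fixed points into degrees.

\begin{corollary}\label{cor:divisors}
Let $E$ be a component of $D$ with meridian $\gamma$, and let $e\ge1$. Put $R=\sum eB$, where $B$ ranges over the prime divisors of $\Zb$ above $E$ with ramification index $e$. Then:
\begin{enumerate}[label=(\roman*)]
\item $R$ is an effective Cartier divisor, and $\cO(R)|_R\cong\pi^*\cO(E)|_R$;
\item $\pi_*\cO_R$ is a locally free $\cO_E$-module of rank at most $\Fix_Z(\gamma^e)$.
\end{enumerate}
\end{corollary}

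\begin{proof}
In the local model, the preimage of $E$ is a single toric divisor, which is locally irreducible. Distinct prime divisors above $E$ are therefore disjoint. So $R$ is a union of connected components of the Cartier divisor $\pi^*E$, and (i) follows.

The local models are Cohen--Macaulay and $\Yb$ is smooth, so $\pi$ is flat. Hence $\pi_*\cO_R$ is a direct summand of the vector bundle $(\pi_*\cO_{\Zb})|_E$. Over a general point of $E$, the points of $\Zb$ are the cycles of $\gamma$ on $\Omega$, and ramification indices are cycle lengths. The rank is thus the number of sheets on cycles of length $e$. All of these are fixed by $\gamma^e$.
\end{proof}

\subsection{Lattice points of the cover}
By Proposition \ref{prop:local}, $Z\subset\Zb$ is a toroidal embedding without self-intersections. Let $(\Zt,\widetilde D)$ be a toroidal resolution, with cone complex $\Sigma_Z$ and morphism $\widetilde\pi:\Zt\to\Yb$.

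\begin{proposition}\label{prop:lattice}
With this notation:
\begin{enumerate}[label=(\roman*)]
\item $K_{\Zt}+\widetilde D=\widetilde\pi^*(K_{\Yb}+D)$.
\item Every lattice point $u$ of $\Sigma_Z$ lies over a lattice point $w$ of $\Sigma$, in the sense that $\ord_u$ restricts to $\ord_w$ and $\gamma_u$ maps to $\gamma_w$.
\item If $\gamma_w$ fixes every sheet, then every extension of $\ord_w$ to $\C(Z)$ is $\ord_u$ for some lattice point $u$ over $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Locally, $\widetilde\pi$ is a toric morphism that comes from a finite-index inclusion of lattices. This gives (i) and (ii).

For (iii), write $w=ew_0$ with $w_0$ primitive. Subdividing $\Sigma$ subdivides the cone complex of $\Zb$ and changes neither set of lattice points. We may therefore assume that $w_0$ corresponds to a component $E$ of $D$. The extensions of $\ord_w$ are the valuations $(e/e_B)\ord_B$, where $B$ is a prime divisor above $E$ and $e_B$ is its ramification index. The integer $e_B$ is the length of a cycle of $\gamma_{w_0}$, so it divides $e$. We take $u$ to be $e/e_B$ times the primitive lattice point of $B$.
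\end{proof}

\begin{example}
If $\Yb=\overline{\mathcal M}_{0,r}$, then a lattice point is a stable tree with positive integer edge lengths, and $\gamma_w$ is the corresponding multitwist. If $Z$ is a component of a Hurwitz space, then a sheet is a monodromy representation. Reading it along an embedding of the tree gives a decorated tree in the sense of \cite{Gly25}. The lattice $\Lambda$ consists of the multitwists that lift.
\end{example}

\section{Pluricanonical forms from fixed points}\label{sec:count}

Let $(\Yb,D)$ be an snc pair of dimension $n\ge1$. Suppose we are given an ample line bundle $L$, an integer $a\ge1$ and a nonzero section
\begin{equation}\label{eq:section}
s\in H^0\bigl(\Yb,\,a(K_{\Yb}+D)-L\bigr)\qquad\text{with}\qquad\dv(s)\ge D.
\end{equation}
Let $W(s)$ be the set of lattice points $w$ with $\ord_w(s)<a$. This set is finite, because $\ord_w(s)\ge\ord_w(D)$.

\begin{proposition}\label{prop:count}
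There is a constant $c>0$ such that a connected \'etale cover $Z\to Y$ of finite degree $d$ is of general type whenever $\Fix_Z(\gamma_w)\le cd$ for all $w\in W(s)$.
\end{proposition}

\begin{proof}
We begin with choices that do not depend on $Z$. Let $\mu:Y^*\to\Yb$ come from a smooth projective subdivision in which the ray through each $w\in W(s)$ is a cone. Let $E_w\subset Y^*$ be the divisor of this ray, and write $w=e_ww_0$ with $w_0$ primitive. We continue to write $L$ for $\mu^*L$. Choose a very ample line bundle $\Theta$ on $Y^*$ such that $\Theta-L$ and all the $\Theta+E_w$ are base point free. Put
\[C_w=n\,a\,(a+1)^{n-1}\,(\Theta^{n-1}\cdot E_w),\]
and choose $c>0$ with $c\sum_{w\in W(s)}C_w\le(L^n)/2$.

Now let $Z$ be as in the statement, and let $\pi:Z^*\to Y^*$ be the normalisation of $Y^*$ in $Z$. Let $R_w$ be the divisor of Corollary \ref{cor:divisors} for $E_w$ and $e_w$. The vector bundle $\mathcal F_w=\pi_*\cO_{R_w}$ on $E_w$ has rank at most $\Fix_Z(\gamma_w)\le cd$. For $m\ge1$, let
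\[V_m\subset H^0(Z^*,m\,\pi^*L)\]
be the subspace of sections that vanish on $am\,R_w$ for every $w\in W(s)$.

\textit{Step 1: elements of $V_m$ give regular forms.} Let $(\Zt,\widetilde D)$ be a toroidal resolution of $Z^*$, and let $t\in V_m$. By Proposition \ref{prop:lattice}(i), the product $s^mt$ is a section of $am(K_{\Zt}+\widetilde D)$. We show that it vanishes to order at least $am$ along each component $B$ of $\widetilde D$.

By Proposition \ref{prop:lattice}(ii), $\ord_B$ restricts to $\ord_w$ for some lattice point $w$. If $w\notin W(s)$, then $\ord_B(s^m)\ge am$. If $w\in W(s)$, then $\ord_B$ restricts to $e_w\ord_{E_w}$. In this case $B$ is the strict transform of a prime divisor of $Z^*$ above $E_w$ with ramification index $e_w$. That divisor is a component of $R_w$, so $\ord_B(t)\ge am$. Thus multiplication by $s^m$ is an injection
\[V_m\hookrightarrow H^0(\Zt,\,am\,K_{\Zt}).\]

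\textit{Step 2: $V_m$ is large.} In this step $Z$ is fixed and $m\to\infty$, so error terms may depend on $Z$. The bundle $\pi^*L$ is nef and big, and therefore
\[h^0(Z^*,m\,\pi^*L)=d\,(L^n)\frac{m^n}{n!}+O(m^{n-1}).\]

Fix $w\in W(s)$, and filter $\cO_{Z^*}$ by the ideals $\cO(-qR_w)$. By Corollary \ref{cor:divisors}(i) and the projection formula, vanishing on $am\,R_w$ imposes at most
\begin{equation}\label{eq:conditions}
\sum_{q=0}^{am-1}h^0\bigl(E_w,\ \mathcal F_w\otimes(mL-qE_w)\bigr)
\end{equation}
linear conditions. For each $q$ in this range, the line bundle
\[(a+1)m\,\Theta-(mL-qE_w)=m(\Theta-L)+q(\Theta+E_w)+(am-q)\Theta\]
is base point free, so it has a section that does not vanish identically on $E_w$. Since $\mathcal F_w$ is locally free and $E_w$ is irreducible, multiplication by this section is injective. Each term of \eqref{eq:conditions} is therefore at most
\[h^0\bigl(E_w,\mathcal F_w\otimes(a+1)m\Theta\bigr)=\operatorname{rk}(\mathcal F_w)\,(\Theta^{n-1}\cdot E_w)\frac{((a+1)m)^{n-1}}{(n-1)!}+O(m^{n-2}).\]
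So \eqref{eq:conditions} is at most $cd\,C_w\,m^n/n!+O(m^{n-1})$. Summing over $w$ gives
\[\dim V_m\ \ge\ \frac{d\,(L^n)}{2}\cdot\frac{m^n}{n!}+O(m^{n-1}).\]
Together with Step 1, this shows that $K_{\Zt}$ is big.
\end{proof}

\section{Pluricanonical forms from big representations}\label{sec:forms}

Proposition \ref{prop:count} says nothing about a cover in which some $\gamma_w$ with $w\in W(s)$ acts trivially. Such loops do occur at the boundary: in Example \ref{ex:dihedral}, degenerations of compact type give loops that act trivially for every $N$. We now choose $s$ so that $W(s)$ avoids them.

\begin{proposition}\label{prop:form}
Let $Y$ and $\tau$ be as in Theorem \ref{thm:criterion}, and let $(\Yb,D)$ be an snc compactification of $Y$. There exist $L$, $a$ and $s$ as in \eqref{eq:section} such that $\tau(\gamma_w)\ne1$ for every $w\in W(s)$.
\end{proposition}

\begin{proof}
\textit{Step 1: a torsion-free level.} The image of $\tau$ is a finitely generated linear group. By Selberg's lemma, it has a torsion-free normal subgroup of finite index that lies in the identity component $\mathbf G$ of its Zariski closure. This subgroup is Zariski dense in $\mathbf G$. Let $Y'\to Y$ be the corresponding Galois cover, with finite group $\Gamma$. Let $(\Yb',D')$ be a toroidal resolution of the normalisation of $\Yb$ in $Y'$, with morphism $p:\Yb'\to\Yb$ and cone complex $\Sigma'$.

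\textit{Step 2: separating the trivial monodromy.} For each cone $\sigma$ of $\Sigma'$, the map $u\mapsto\tau(\gamma_u)$ extends to a homomorphism from the lattice of $\sigma$ to a torsion-free group. Its kernel is a saturated sublattice. The lattice points of $\sigma$ with $\tau(\gamma_u)=1$ are therefore exactly the lattice points of a rational polyhedral subcone. After subdividing, we may assume that each of these subcones is a union of cones.

Write $D'=D'_0+D'_\infty$, where $D'_0$ consists of the components whose meridians lie in $\ker\tau$. If $\tau(\gamma_u)=1$, then all rays of the smallest cone containing $u$ belong to $D_0'$. Hence
\begin{equation}\label{eq:trivial}
\tau(\gamma_u)=1\quad\Longrightarrow\quad\ord_u(D'_0)\ge1.
\end{equation}

\textit{Step 3: a form on the cover.} The kernel of $\pi_1(Y')\to\pi_1(\Yb'\smallsetminus D'_\infty)$ is normally generated by the meridians of $D_0'$. So $\tau$ extends to a big and Zariski dense representation of $\pi_1(\Yb'\smallsetminus D'_\infty)$ in $\mathbf G(\C)$. By Theorem \ref{thm:CDY}, the divisor $K_{\Yb'}+D'_\infty$ is big.

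Fix an ample line bundle $L_0$ on $\Yb$. By Kodaira's lemma, $b(K_{\Yb'}+D'_\infty)-p^*(L_0+D)$ has a nonzero section for some $b\ge1$. Proposition \ref{prop:lattice}(i) gives $K_{\Yb'}+D'_\infty=p^*(K_{\Yb}+D)-D_0'$. We thus obtain a nonzero section
\[s_0\in H^0\bigl(\Yb',\,p^*(b(K_{\Yb}+D)-L_0)\bigr)\qquad\text{with}\qquad\dv(s_0)\ge bD'_0+p^*D.\]

\textit{Step 4: descending the form.} Put $a=b|\Gamma|$ and $L=|\Gamma|L_0$. Let $s$ be the norm of $s_0$ from $\C(Y')$ to $\C(Y)$, which is a nonzero rational section of $a(K_{\Yb}+D)-L$. If $v$ is a valuation of $\C(Y)$ that is trivial on $\C$, and $v'$ extends $v$ to $\C(Y')$, then
\begin{equation}\label{eq:norm}
v(s)=\sum_{g\in\Gamma}(v'\circ g)(s_0)\ \ge\ \sum_{g\in\Gamma}\Bigl(b\,(v'\circ g)(D'_0)+v(D)\Bigr).
\end{equation}
Applying this to the prime divisors of $\Yb$ shows that $s$ is regular and that $\dv(s)\ge D$.

Finally, let $w$ be a lattice point with $\tau(\gamma_w)=1$, and take $v=\ord_w$. The loop $\gamma_w$ fixes every sheet of $Y'$. By Proposition \ref{prop:lattice}(iii), each $v'\circ g$ is $\ord_u$ for a lattice point $u$ with $\tau(\gamma_u)=1$. Now \eqref{eq:trivial} and \eqref{eq:norm} give $\ord_w(s)\ge b|\Gamma|=a$, so $w\notin W(s)$.
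\end{proof}

\begin{repeatcriterion}
Let $Y$ be a smooth variety of positive dimension, and let $\tau:\pi_1(Y)\to\GL_m(\C)$ be a big representation whose Zariski closure has semisimple identity component. There exist $c>0$ and a finite set $S\subset\pi_1(Y)\smallsetminus\ker\tau$ such that a connected \'etale cover $Z\to Y$ of finite degree $d$ is of general type whenever $\Fix_Z(\gamma)\le cd$ for all $\gamma\in S$.
\end{repeatcriterion}

\begin{proof}
Take $s$ from Proposition \ref{prop:form}, put $S=\{\gamma_w\mid w\in W(s)\}$, and apply Proposition \ref{prop:count}.
\end{proof}

\section{\texorpdfstring{$\ell$}{l}-adic towers}\label{sec:towers}

We need three lemmas. In the first two, $\g$ is a nonzero semisimple Lie algebra over $\Q_\ell$ and $\Pi$ is a compact open subgroup of $\Aut(\g)$. The Lie algebra of $\Pi$ is then $\g$. Moreover,
\begin{equation}\label{eq:centraliser}
\text{an element of $\Pi$ with open centraliser is trivial.}
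\end{equation}
Indeed, such an element $\gamma$ commutes with every $\operatorname{ad}(\xi)$, so that $\operatorname{ad}(\gamma\xi)=\operatorname{ad}(\xi)$ for all $\xi\in\g$, and $\operatorname{ad}$ is injective.

\subsection{Fixed points}

\begin{lemma}\label{lem:fixed}
Let $U_1\supset U_2\supset\cdots$ be open subgroups of $\Pi$ with intersection $H$. Suppose that the Lie algebra of $H$ contains no nonzero ideal of $\g$. Then, for every $\gamma\neq1$ in $\Pi$, the proportion of points of $\Pi/U_n$ fixed by $\gamma$ tends to zero.
\end{lemma}

\begin{proof}
The proportion is the Haar measure of $\{x\in\Pi\mid x^{-1}\gamma x\in U_n\}$. It tends to the measure of $T=\{x\in\Pi\mid x^{-1}\gamma x\in H\}$. Since $H$ is a closed analytic submanifold, $T$ is locally the zero set of finitely many convergent power series. The zero set of a nonzero power series on a ball has measure zero. So if $T$ has positive measure, then it contains a coset $x_0V$ of an open subgroup $V$.

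Suppose that this happens, and put $\gamma'=x_0^{-1}\gamma x_0$. The conjugates of $\gamma'$ by $V$ lie in $H$. They generate a closed subgroup $M\le H$ that is normalised by $V$. The Lie algebra of $M$ is an ideal of $\g$, so it is zero and $M$ is finite. Then $\gamma'$ has open centraliser, and \eqref{eq:centraliser} gives $\gamma=1$, a contradiction.
\end{proof}

\subsection{Descent to the Shafarevich quotient}

\begin{lemma}\label{lem:descent}
Let $X$ be a smooth variety and let $\rho:\pi_1(X)\to\Pi$ have dense image. There exist a dense open set $X^\circ\subset X$, a smooth variety $Y$ of positive dimension, a surjective morphism $f:X^\circ\to Y$, and a big homomorphism $\tau:\pi_1(Y)\to\Pi$, such that $\rho=\tau\circ f_*$ on $\pi_1(X^\circ)$. If $\rho$ is big, then $\dim Y=\dim X$.
\end{lemma}

\begin{proof}
Let $f$ be the Shafarevich map of $\rho$. After shrinking source and target, we may assume that $Y$ is smooth and that $f:X^\circ\to Y$ is a smooth morphism and a topological fibre bundle with connected fibres. For a fibre $X_y$ there is then an exact sequence
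\[\pi_1(X_y)\longrightarrow\pi_1(X^\circ)\longrightarrow\pi_1(Y)\longrightarrow1.\]
Take $y$ very general. By Theorem \ref{thm:kollar}, the group $\rho(\pi_1(X_y))$ is finite. It is normalised by a dense subgroup of $\Pi$, and hence by $\Pi$. Its elements have open centralisers, so it is trivial by \eqref{eq:centraliser}. Thus $\rho$ descends to a homomorphism $\tau$. Since $\Pi$ is infinite, $\dim Y>0$. If $\rho$ is big, then $X_y$ is a point.

Let $V\subset Y$ be a subvariety through a very general point on which $\tau$ has finite monodromy. The closure of $f^{-1}(V)$ is an irreducible subvariety that contains a very general fibre, and $\rho$ has finite monodromy on it. By Theorem \ref{thm:kollar}, it is contracted by $f$. So $V$ is a point, and $\tau$ is big.
\end{proof}

\subsection{Reduction to a tower}
From now on, $\Pi$ is any compact $\ell$-adic Lie group.

\begin{lemma}\label{lem:konig}
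Let $\mathcal S$ be an infinite set of open subgroups of $\Pi$ that is closed under passing to larger subgroups. Then $\mathcal S$ contains a decreasing sequence whose intersection is not open.
\end{lemma}

\begin{proof}
Let $\mathcal S_n$ be the finite set of members of $\mathcal S$ that contain $\Pi(n+1)$ but not $\Pi(n)$. Since $\mathcal S$ is infinite, some $U\in\mathcal S$ does not contain $\Pi(n)$. For any such $U$, we have $U\Pi(n+1)\in\mathcal S_n$ by \eqref{eq:frattini}. So $\mathcal S_n$ is nonempty, and $U\mapsto U\Pi(n+1)$ defines a map $\mathcal S_{n+1}\to\mathcal S_n$. The inverse limit of these finite sets is nonempty. An element of it is a decreasing sequence whose intersection contains no $\Pi(n)$.
\end{proof}

We can now prove the main theorem.

\begin{repeatmain}
Let $X$ be a smooth variety, let $\Pi$ be a compact $\ell$-adic Lie group with semisimple Lie algebra $\g$, and let $\rho:\pi_1(X)\to\Pi$ have dense image. All but finitely many of the covers $X_U$ dominate a positive-dimensional variety of general type. If $\g$ is simple and $\rho$ is big, then all but finitely many of them are of general type.
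\end{repeatmain}

\begin{proof}
If $U\subset U'$, then $X_U$ is finite over $X_{U'}$. So, for either assertion, the set of subgroups for which it fails is closed under passing to larger subgroups. By Lemma \ref{lem:konig}, it suffices to take a sequence $U_1\supset U_2\supset\cdots$ whose intersection $H$ is not open, and to prove the assertion for $X_{U_n}$ with $n$ large.

Let $\mathfrak h\neq\g$ be the Lie algebra of $H$, and let $\mathfrak n$ be the largest ideal of $\g$ inside $\mathfrak h$. The stabiliser of $\mathfrak n$ in $\Pi$ is open, because $\g$ has finitely many ideals. It contains $H$, so by compactness it contains $U_n$ for large $n$. Replacing $\Pi$ by this stabiliser and $X$ by the corresponding cover, we may assume that $\Pi$ preserves $\mathfrak n$.

The adjoint action gives a homomorphism $q:\Pi\to\Aut(\g/\mathfrak n)$. Its image is open, since every derivation of $\g/\mathfrak n$ is inner. By compactness, $\bigcap q(U_n)=q(H)$. The Lie algebra $\mathfrak h/\mathfrak n$ of this group contains no nonzero ideal of $\g/\mathfrak n$.

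Apply Lemma \ref{lem:descent} to $q\circ\rho$, obtaining $f:X^\circ\to Y$ and a big homomorphism $\tau:\pi_1(Y)\to q(\Pi)$ with dense image. The Zariski closure of this image has the semisimple group $\Aut(\g/\mathfrak n)^\circ$ as its identity component. After choosing a field embedding $\Q_\ell\hookrightarrow\C$, we may apply Theorem \ref{thm:criterion} to $\tau$. Let $c$ and $S$ be the resulting data.

Let $Y_n\to Y$ be the cover with fibre $q(\Pi)/q(U_n)$. By Lemma \ref{lem:fixed}, for large $n$ each element of $S$ fixes a proportion at most $c$ of its sheets. So $Y_n$ is of general type, and $f$ induces a dominant rational map $X_{U_n}\dashrightarrow Y_n$.

If $\g$ is simple, then $\mathfrak n=0$ and $q$ has finite kernel. If moreover $\rho$ is big, then so is $q\circ\rho$. In this case $X_{U_n}$ is generically finite over $Y_n$, and is therefore of general type.
\end{proof}

\section{Rational points}\label{sec:points}

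In this section we assume the Bombieri--Lang conjecture. We first record the form in which we use it. Let $Z$ be a geometrically irreducible variety over a number field $F\subset\C$, and suppose that $Z_\C$ dominates a positive-dimensional variety $V$ of general type. Then $Z(F)$ is not Zariski dense.

To see this, take $V$ smooth and projective, and spread out $V$ and the map over a finitely generated $F$-algebra. At a general closed point, the map remains dominant, and the target remains of general type by semicontinuity of plurigenera. The conjecture applies to this target over its field of definition, which is a number field.

\subsection{Galois images}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Each open subgroup $U\le\Pi$ defines a connected \'etale cover $X_U$ over $F$. A point $x\in X(F)$ lifts to $X_U(F)$ exactly when $U$ contains a conjugate of $\Pi_x$. Let $\mathcal S$ be the set of $U$ for which $X_U(F)$ is Zariski dense.

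If $U\in\mathcal S$, then $X_U$ has a rational point and so is geometrically connected. Hence $[\Pi:U]=[\overline\Pi:U\cap\overline\Pi]$, and over $\C$ the cover $X_U$ is the level cover of $U\cap\overline\Pi$. The image of the topological fundamental group is dense in $\overline\Pi$. By Theorem \ref{thm:main} and the remark above, $U\cap\overline\Pi$ is one of finitely many subgroups. The members of $\mathcal S$ thus have bounded index. So there are finitely many of them, and they all contain some $\Pi(n)$.

Put $\Pi'=\Pi(n)$, and suppose that $\Pi_x\not\supset\Pi'$. By \eqref{eq:frattini}, the group $U=\Pi_x\Pi(n+1)$ does not contain $\Pi(n)$, so $U\notin\mathcal S$. There are finitely many such groups $U$, and $x$ lifts to $X_U(F)$. These points $x$ therefore lie in a finite union of sets that are not Zariski dense.
\end{proof}

\subsection{Torsion}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
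Weil restriction preserves the group of rational points and multiplies the dimension by $[F:\Q]$, so we may assume that $F=\Q$. By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarisation \cite{Zar85}. Every principally polarised abelian variety of a given dimension over $\Q$ is a fibre, over a rational point, of a single abelian scheme with quasi-projective base. One can take Mumford's family of linearly rigidified abelian varieties \cite[Proposition 7.3]{GIT}.

It is therefore enough to bound $|A_x(\Q)[\ell^\infty]|$ for $x\in X(\Q)$, where $A\to X$ is one abelian scheme. By Noetherian induction, it is enough to do this on a nonempty open subset of $X$. We may assume that $X$ is smooth and connected and has a rational point $x_0$, so that it is geometrically connected.

Let $T$ be the Tate module, with monodromy group $\Pi$. By Lemma \ref{lem:deligne} and Corollary \ref{cor:open}, after shrinking $X$ every $\Pi_x$ contains a fixed open normal subgroup $\Pi'$. Then
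\[A_x(\Q)[\ell^\infty]\cong(T\otimes\Q_\ell/\Z_\ell)^{\Pi_x}\subset(T\otimes\Q_\ell/\Z_\ell)^{\Pi'}.\]
The last group does not depend on $x$. It is fixed by $\Pi'\cap\Pi_{x_0}$, so it consists of torsion points of $A_{x_0}$ over a single number field. It is finite by the Mordell--Weil theorem.
\end{proof}

\section{Modular towers}\label{sec:MT}

We keep the notation of Section \ref{subsec:introMT}. Let $M$ be the abelianisation of $P$, which is a nonzero free $\Z_\ell$-module of finite rank. The kernel of $G_n\to G$ is an $\ell$-group that surjects onto $M/\ell^nM$.

Let $C_n\to\mathbb P^1$ be a $G_n$-cover in $\cH_n$, and let $C\to\mathbb P^1$ be its quotient $G$-cover. The genus $g$ of $C$ does not depend on $n$. Since the inertia groups have order prime to $\ell$, the map $C_n\to C$ is \'etale. Writing $J$ for the Jacobian of $C$ and $T$ for its Tate module, we obtain a surjection
\begin{equation}\label{eq:psi}
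\psi_n:\ T/\ell^nT=J[\ell^n]\longrightarrow M/\ell^nM.
\end{equation}

\subsection{The geometric statement}

\begin{proof}[Proof of Corollary \ref{cor:MT}(i)]
Since $G$ has trivial centre, $G$-covers have no automorphisms, and the smooth variety $Z_0$ carries a universal family \cite{FV91}. Enlarge the common field of definition $F$ so that there is a point $z\in Z_0(F)$. Let $T$ be the Tate module of the Jacobian at $z$, and let $\Pi$ be the closure of the image of $\pi_1(Z_0(\C),z)$ in $\GL(T)$. By Lemma \ref{lem:deligne}, its Lie algebra is semisimple.

The construction \eqref{eq:psi} maps the fibre of $Z_n$ over $z$ to $\Hom(T,M/\ell^nM)$. This map is equivariant for both $\pi_1(Z_0(\C),z)$ and $\Gal(\overline F/F)$. Its image $O_n$ is therefore a single $\Pi$-orbit and is stable under the Galois group. Reduction gives surjections $O_{n+1}\to O_n$.

Suppose that the sizes $|O_n|$ are bounded. Then $\varprojlim O_n$ is a finite, nonempty, Galois-stable set of surjections $T\to M$. So an open subgroup of the Galois group acts trivially on a nonzero torsion-free quotient of $T$. This is impossible, because by Weil's theorem the Frobenius eigenvalues at a place of good reduction prime to $\ell$ are not roots of unity.

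Hence $|O_n|\to\infty$. The stabiliser $U_n\le\Pi$ of a point of $O_n$ has index $|O_n|$, and $Z_n$ covers $(Z_0)_{U_n}$. By Theorem \ref{thm:main}, for large $n$ there is a dominant rational map from $Z_n$ to a positive-dimensional variety $V$ of general type. The group $\PGL_2$ is a rational variety and $V$ is not uniruled, so this map is constant on general $\PGL_2$-orbits. It therefore factors through $Z_n^\rd$.
\end{proof}

\begin{remark}\label{rem:product}
The components $Z_n^\rd$ need not be of general type. Let $\ell\ge5$, and let $G$ be the product of the dihedral group of order $2\ell$ with $S_3$. Take four classes of reflections in the first factor and four classes of transpositions in the second. Then $G_n$ is the product of the dihedral group of order $2\ell^{n+1}$ with $S_3$, and $\cH_n$ is an open subset of the product of the two corresponding Hurwitz spaces. The second of these is dominated by the space of cubic rational maps, so it is unirational. Fixing the dihedral cover and varying the other one shows that $\cH_n^\rd$ is uniruled for every $n$.
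\end{remark}

\subsection{The arithmetic statement}

\begin{proof}[Proof of Corollary \ref{cor:MT}(ii)]
Let $n\ge1$. A point of $\cH_n^\rd(F)$ gives a curve $C_n$ over $\overline F$ with an action of $G_n$, whose isomorphism class is Galois invariant. By \eqref{eq:psi}, we have $g\ge1$. The isomorphism class of $C$ is also Galois invariant. So $C$ has a model over an extension $F_1/F$ of degree bounded in terms of $g$. For $g=1$ this follows from the $j$-invariant, and for $g\ge2$ from the fine moduli space of curves with level-three structure.

Each Galois conjugate of $C_n$ over $F_1$ is isomorphic to $C_n$ as a $G_n$-curve, and such an isomorphism induces an automorphism of $C$ over $\overline F$. So each Galois conjugate of $\psi_n$ is the composite of $\psi_n$ with an automorphism of $C$. These automorphisms act on $T$ through a group of order at most $84g$. Hence $\psi_n$ is Galois invariant over an extension $F_2/F$ of degree bounded in terms of $g$.

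The abelian variety $J/\ker\psi_n$ is defined over $F_2$ and has dimension $g$. It contains $J[\ell^n]/\ker\psi_n\cong M/\ell^nM$ as a group of $F_2$-rational points, so it has an $F_2$-rational point of order $\ell^n$. Corollary \ref{cor:torsion} now bounds $n$.
\end{proof}

\end{document}
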